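\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\m}{\mathfrak{m}}

\title{Kodaira fibrations and the Hodge-theoretic section conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a Hodge-theoretic form of Grothendieck's section conjecture for every non-isotrivial smooth projective family of curves of genus at least two over a smooth projective complex variety. A splitting of the sequence of topological fundamental groups comes from an algebraic section if and only if it respects variations of Hodge structure and their cohomology. The algebraic section is then unique. No hypothesis on the monodromy is needed, and without the Hodge condition the statement is known to be false.

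The proof uses a single Kodaira--Parshin variation, together with all finite \'etale covers to which the splitting lifts. We obtain the algebraic section from a compact curve in an infinite cover of the family.
\end{abstract}
\maketitle

\section{Introduction}

Our aim is to determine which continuous sections of a family of complex curves are homotopic to algebraic ones. This is the complex counterpart of Grothendieck's section conjecture, with topological fundamental groups in place of \'etale ones. Fundamental groups alone do not settle the question. We show that they do once Hodge theory is taken into account, for all non-isotrivial smooth projective families over a projective base.

The new ingredient is a way to extract a compact curve from the vanishing of periods. A section compatible with Hodge theory determines a holomorphic section $\Phi$ of a negative line bundle on an infinite cover of the total space. If the divisor of $\Phi$ had no compact component, then some holomorphic two-form divisible by $\Phi$ would have non-zero integral over the section. A Runge-type theorem transports this form to a finite cover, where Hodge theory forces the integral to vanish. So a compact component exists, and intersection theory shows that its image is a section.

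\subsection{The section conjecture}
For a smooth projective curve $X$ of genus at least $2$ over a finitely generated field $k$ of characteristic zero, Grothendieck \cite{Gro} conjectured that the points of $X(k)$ correspond bijectively to conjugacy classes of splittings of $\pi_1^{\text{\'et}}(X)\to\operatorname{Gal}(\bar k/k)$. Li, Litt, Salter and Srinivasan \cite{LLSS} used surface bundles to verify this for the generic curve and many of its degenerations, by showing that no splitting exists. We are concerned with the complementary problem of recovering a point from a splitting.

Throughout, $B$ is a smooth connected projective complex variety of dimension $d\geq1$. We let $\pi:X\to B$ be a smooth projective morphism whose fibers are connected curves of genus $g\geq 2$, and we assume that $\pi$ is not isotrivial. When $d=1$, one calls $\pi$ a \emph{Kodaira fibration}. Writing $\Delta$ for the fundamental group of a fiber, we have an exact sequence
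\begin{equation}\label{fund}
1\to\Delta\to\pi_1(X)\to\pi_1(B)\to1.
\end{equation}
The fibers are aspherical and $\Delta$ has trivial center. Hence splittings of \eqref{fund} up to $\Delta$-conjugacy are the same as homotopy classes of continuous sections of $\pi$. We always represent such a class by a $C^\infty$ section $s$.

Splittings need not be algebraic. Lee and Serv\'an constructed counterexamples, and Xu deduced that some Kodaira fibrations have a continuous section but no algebraic section \cite{Xu24}.

\subsection{The Hodge-theoretic section conjecture}
Xu \cite{Xu24,Xu25} proposed that variations of Hodge structure should supply the missing information. By a \emph{variation} we mean a polarizable pure variation of $\Q$-Hodge structure whose local system admits a lattice. Its cohomology on a smooth projective variety carries a functorial Hodge structure, by Deligne and Zucker \cite{Zuc}.

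\begin{definition}\label{def:hodge}
A section $s$, or the corresponding splitting, is \emph{Hodge} if, for each variation $\V$ on $X$, the local system $s^*\V$ can be given the structure of a variation of the same weight, in such a way that:
\begin{enumerate}
\item these structures respect morphisms and tensor products, and $s^*\pi^*\mathbb U=\mathbb U$ for every variation $\mathbb U$ on $B$;
\item $s^*:H^{2d}(X,\V)\to H^{2d}(B,s^*\V)$ is a morphism of Hodge structures.
\end{enumerate}
\end{definition}

This depends only on the homotopy class of $s$, and algebraic sections are Hodge. By the \emph{Hodge-theoretic section conjecture} we mean the assertion that there are no other Hodge splittings.

\subsection{Main results}
\subsubsection{Geometric results}
\begin{theorem}\label{thm:main}
For every family $\pi:X\to B$ as above, the map
\[
\{\text{algebraic sections of }\pi\}\longrightarrow\{\text{Hodge splittings of \eqref{fund}}\}/\text{conjugacy}
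\]
is a bijection.
\end{theorem}

In particular, $\pi$ has an algebraic section exactly when \eqref{fund} has a Hodge splitting. For Kodaira fibrations, condition (2) can be replaced by a condition on mixed variations, as in Xu's formulation. Let $\mathrm{VMHS}(X)$ denote the category of admissible graded-polarizable variations of mixed $\Q$-Hodge structure admitting a lattice.

\begin{corollary}\label{cor:functor}
Let $s$ be a continuous section of a Kodaira fibration. Suppose that the functor $s^*$ on local systems lifts to a tensor functor $\sigma:\mathrm{VMHS}(X)\to\mathrm{VMHS}(B)$ which preserves weight filtrations and satisfies $\sigma\pi^*=\mathrm{id}$. Then $s$ is homotopic to a unique algebraic section.
\end{corollary}

\subsubsection{A criterion involving one variation}
The proof gives a stronger statement. A \emph{neighborhood} of $s$ is a connected finite \'etale cover $X'\to X$ together with a lift $s':B\to X'$ of $s$. In Section \ref{sec:prym} we recall the Prym variation $\PP$ on $X$. It has weight one, rank $2h$, and a symplectic form $Q$. We use the same notation for an object and for its pullback to a cover.

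\begin{theorem}\label{thm:criterion}
Let $s$ be a section of a Kodaira fibration. Suppose that $s^*\PP$ underlies a variation $\W$ of weight one for which $Q:\W\otimes\W\to\Q(-1)$ is a morphism. Put $\M=\bigwedge^h\PP\otimes\pi^*\bigwedge^h\W$. Suppose also that for every neighborhood $(X',s')$:
\begin{enumerate}
\item[(i)] the class $[s']\in H^2(X',\Z)$ has type $(1,1)$;
\item[(ii)] the following composite is a morphism of Hodge structures:
\[
\tau_{X'}:H^2(X',\M)\xrightarrow{\ s'^*\ }H^2\Bigl(B,{\textstyle\bigwedge^h}\W\otimes{\textstyle\bigwedge^h}\W\Bigr)\xrightarrow{\ \wedge^hQ\ }H^2(B,\Q(-h))=\Q(-h-1).
\]
\end{enumerate}
Then $s$ is homotopic to a unique algebraic section.
\end{theorem}

\begin{remark}
We do not prove Grothendieck's arithmetic conjecture. The compactness of $B$ is used throughout, and we do not treat families with singular fibers. Xu also considers functors which do not lie over a continuous section; our results say nothing about those.
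\end{remark}

\subsection{Relation to previous work}
The closest precursors are \cite{Xu24,Xu25}. There Xu proves the injectivity part of his Hodge-theoretic section question, and shows that the universal curve of genus $g\geq3$ has no Hodge-theoretic splitting. He also reports that Hain's method \cite{Hai} answers the question over $\mathcal M_g$ for $g>4$. As far as we know, no surjectivity statement was available for arbitrary Kodaira fibrations. In our setting injectivity is a quick consequence of Arakelov's theorem, and the content of Theorem \ref{thm:main} is surjectivity. On the arithmetic side, a proof of the $p$-adic section conjecture has been announced in \cite{OAI}, and Luo and Watanabe \cite{LW} treat generic pointed curves. We use neither result.

Several of our tools are borrowed. The passage to neighborhoods follows Tamagawa \cite{Tam}, and cycle classes of sections were studied by Esnault and Wittenberg \cite{EW}. The variation $\PP$ is the version of the Kodaira--Parshin construction used by Lawrence and Venkatesh \cite{LV}, whose monodromy theorem we need. Plurisubharmonic exhaustions built from Hodge theory are standard in work on the Shafarevich conjecture, for example \cite{Eys}. Our use of $L^2$ estimates on covering spaces is in the tradition of Napier and Ramachandran \cite{Nap,NR}.

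\subsection{Structure of the paper}
Section \ref{sec:prelim} reduces the problem to a statement about homology classes in neighborhoods and recalls the Prym variation. Section \ref{sec:analytic} contains two results from several complex variables. In Section \ref{sec:periods} we construct the infinite cover and find a compact curve in it. The main results are deduced in Section \ref{sec:consequences}.

\section{Kodaira fibrations and their covers}\label{sec:prelim}
Until Section \ref{sec:higher}, the base $B$ is a curve. Classes of curves and sections are taken in rational cohomology unless stated otherwise.

\subsection{Intersection numbers}
Let $\psi=c_1(\omega_{X/B})$, and let $F$ be the class of a fiber. By a theorem of Arakelov \cite{Ara}, the relative canonical bundle of a Kodaira fibration is ample.

\begin{lemma}\label{lem:intersection}
Let $s,t$ be $C^\infty$ sections of $\pi$.
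\begin{enumerate}
\item If $[t]-[s]$ is a multiple of $F$, then $[t]=[s]$.
\item If an irreducible algebraic curve $C\subset X$ has class $n[s]$, then $n=1$ and $C$ is an algebraic section. Moreover $[s]^2<0$, and no other irreducible curve has class $[s]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The normal bundle of a section is the vertical tangent bundle. So $[s]^2+\psi\cdot[s]=0$, and likewise for $t$. If $[t]=[s]+kF$, subtracting these identities gives $2k+(2g-2)k=0$. This proves (1).

In (2), $n=C\cdot F$ is the degree of $C$ over $B$, and it is positive because $[C]\neq0$. By ampleness, $e=\psi\cdot[s]$ is positive, and $[s]^2=-e$. Adjunction and Riemann--Hurwitz give
\[
e(n-n^2)=C^2+\psi\cdot C=2p_a(C)-2-n(2g(B)-2)\geq0.
\]
Hence $n=1$. Uniqueness holds because distinct irreducible curves have non-negative intersection number.
\end{proof}

\subsection{Neighborhoods of a section}
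Use $s$ to write $\pi_1(X)=\Delta\rtimes\Gamma$, where $\Gamma=\pi_1(B)$. Neighborhoods of $s$ correspond to the subgroups $\Delta'\rtimes\Gamma$, with $\Delta'\subset\Delta$ a $\Gamma$-stable subgroup of finite index. They form a cofiltered system, and each of them is again a Kodaira fibration over $B$. Since $\Delta$ is finitely generated and residually finite, these subgroups have intersection $\Gamma$.

\begin{proposition}\label{prop:limit}
Suppose that every neighborhood $(X',s')$ has an algebraic section $x'$ with $[x']=[s']$. Then $s$ is homotopic to a unique algebraic section.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:intersection}, each $x'$ is unique. So a morphism of neighborhoods $X''\to X'$ carries $x''$ to $x'$. Let $x$ be the section obtained for $X$ itself.

The set $A(X')=\{b\in B:x'(b)=s'(b)\}$ is compact. It is non-empty, since $[x']\cdot[s']=[s']^2\neq0$. As $A(X'')\subset A(X')$, some point $b$ lies in all of these sets. Take $s(b)=x(b)$ as base point. Then $x_*\pi_1(B,b)\subset\pi_1(X',s'(b))$ for every $X'$, and therefore $x_*\pi_1(B,b)\subset s_*\pi_1(B,b)$. Two splittings with nested images are equal. Uniqueness follows from Lemma \ref{lem:intersection}.
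\end{proof}

\subsection{The Prym variation}\label{sec:prym}
The construction in this paragraph works over a base of any dimension. Fix a prime $p\geq3$. For $x\in X_b$, consider the connected covers $T\to X_b$ of degree $p$ which have monodromy group $\mathbb F_p\rtimes\mathbb F_p^\times$ and are branched at $x$ and nowhere else. There are finitely many, say $T_1,\dots,T_r$, and $r\geq1$. They are totally ramified at $x$ and have no non-trivial automorphisms. They therefore form a smooth projective family $\mathcal T\to H$ over a finite \'etale cover $H\to X$; see \cite[Section 7]{LV}. Let
\[
P_i=\ker\bigl(\operatorname{tr}:H^1(T_i,\Q)\to H^1(X_b,\Q)\bigr).
\]
The spaces $\bigoplus_iP_i$ form a variation $\PP$ of weight one on $X$, polarized by the cup product $Q$. Write $2h$ for its rank and $F^1\mathcal P$ for its Hodge bundle, which has rank $h$.

\begin{theorem}[{\cite[Theorem 8.1]{LV}}]\label{thm:LV}
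The finite-index subgroup of $\pi_1(X_b,x)$ fixing the isomorphism class of every $T_i$ has Zariski-dense monodromy in $\prod_i\operatorname{Sp}(P_i)$.
\end{theorem}

\begin{lemma}\label{lem:transverse}
Let $\Lambda\subset\PP_x\otimes\C$ be a Lagrangian subspace, and let $\Delta'\subset\pi_1(X_b,x)$ have finite index. Then $\delta\cdot F^1\mathcal P_x$ is transverse to $\Lambda$ for some $\delta\in\Delta'$.
\end{lemma}
\begin{proof}
The space $F^1\mathcal P_x$ is a direct sum of Lagrangians in the $P_i\otimes\C$. By Theorem \ref{thm:LV}, the closure of its $\Delta'$-orbit in the Zariski topology contains all such direct sums. Since transversality is Zariski-open, it suffices to find one such sum transverse to $\Lambda$.

Let $e_1,\dots,e_h,f_1,\dots,f_h$ be a union of symplectic bases of the $P_i$. Put $E=\langle e_1,\dots,e_h\rangle$, and choose $I$ so that $\langle e_j:j\in I\rangle$ is a complement to $E\cap\Lambda$ in $E$. Let $\Lambda'$ be spanned by the $e_j$ with $j\in I$ and the $f_j$ with $j\notin I$. A vector in $\Lambda\cap\Lambda'$ is orthogonal to $E\cap\Lambda$ and to the $e_j$ with $j\in I$. It therefore lies in $E^\perp=E$, and hence it is zero.
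\end{proof}

\begin{lemma}\label{lem:ample}
The line bundle $\det F^1\mathcal P$ is ample on $X$.
\end{lemma}
\begin{proof}
Put $\kappa=\pi^*\pi_*(\psi^2)$, a positive multiple of $F$. The map $\mathcal T\to X\times_BH$ has degree $p$ and is totally ramified along the tautological section $D$. So $c_1(\omega_{\mathcal T/H})$ is the pullback of $\psi+(1-p^{-1})D$. Under pushforward to $H$, the classes $\psi^2$, $\psi\cdot D$, $D^2$ become $\kappa$, $\psi$, $-\psi$.

By Grothendieck--Riemann--Roch, twelve times the first Chern class of the Hodge bundle of $\mathcal T/H$ is $p\kappa+(p-p^{-1})\psi$. For the family $X\times_BH$ it is $\kappa$. Subtracting and pushing forward to $X$, we get
\[
12\,c_1(F^1\mathcal P)=r\bigl((p-1)\kappa+(p-p^{-1})\psi\bigr).
\]
This is the sum of a nef class and an ample class.
\end{proof}

\section{Analytic preliminaries}\label{sec:analytic}
An \emph{exhaustion} is a proper real-valued function which is bounded below. Given an exhaustion $\varphi$ of $Y$, we write $Y_c=\{\varphi<c\}$. The letter $K$ denotes the canonical bundle.

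\subsection{A form of Runge's theorem}
We use the following estimate \cite[Chapter VIII, Section 6]{Dem}. Let $(S,\Theta)$ be a compact K\"ahler surface, and let $\cL$ be a Hermitian line bundle on $S$ with curvature at least $\Theta/2$. Then every $\bar\partial$-closed $\cL$-valued $(2,1)$-form $v$ equals $\bar\partial f$ for some $f$ with $\int|f|^2\leq2\int|v|^2$.

\begin{proposition}\label{prop:runge}
Let $S$ be a smooth projective surface with an ample line bundle $\cL$, and let $Y\to S$ be a connected covering space. Suppose that:
\begin{enumerate}
\item $Y$ has a smooth plurisubharmonic exhaustion $\varphi$ such that $|d\varphi|$ is bounded in a metric pulled back from $S$;
\item each compact subset of $Y$ injects into some intermediate finite cover $Y\to S_1\to S$.
\end{enumerate}
Let $a<c$ and $\Omega\in H^0(Y_c,K\otimes\cL)$. Then there are intermediate finite covers $S_j$ and sections $\Omega_j\in H^0(S_j,K\otimes\cL)$ whose pullbacks converge to $\Omega$ locally uniformly on $Y_a$.
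\end{proposition}
\begin{proof}
Give $\cL$ a metric with positive curvature $\Theta$, and use $\Theta$ as the K\"ahler form on all covers. Choose $M>0$ with $i\partial\varphi\wedge\bar\partial\varphi\leq M\Theta$. Fix $a_1\in(a,c)$ and a smooth function $\beta$, compactly supported in $Y_c$, which equals $1$ on $Y_{a_1}$.

For each $j$, choose a smooth non-decreasing function $\chi:\mathbb R\to\mathbb R$ such that
\[
\chi=0\text{ on }(-\infty,a],\qquad\chi\geq j\text{ on }[a_1,\infty),\qquad\chi''\geq-\frac1{2M},
\]
and such that $\chi$ is constant on $[R,\infty)$ for some $R>c$. To construct it, let $\chi'$ rise steeply on $[a,a_1]$ and then return slowly to zero. We have
\[
i\partial\bar\partial\chi(\varphi)=\chi'(\varphi)\,i\partial\bar\partial\varphi+\chi''(\varphi)\,i\partial\varphi\wedge\bar\partial\varphi\geq-\Theta/2.
\]

Choose $S_j$ so that $Y_{R+1}$ injects into it. Extend $\chi(\varphi)$ by a constant to a smooth function $w$ on $S_j$, and extend $\beta\Omega$ by zero. After multiplying the metric of $\cL$ by $e^{-w}$, its curvature is at least $\Theta/2$. Hence there is $f_j$ with $\bar\partial f_j=\bar\partial\beta\wedge\Omega$ and
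\[
\int_{Y_a}|f_j|^2\leq\int_{S_j}|f_j|^2e^{-w}\leq2\int_{Y_c}|\bar\partial\beta\wedge\Omega|^2e^{-w}\leq Ce^{-j},
\]
where $C$ does not depend on $j$. The section $\Omega_j=\beta\Omega-f_j$ is holomorphic on $S_j$, and $\Omega_j\to\Omega$ in $L^2(Y_a)$. For holomorphic sections this implies locally uniform convergence.
\end{proof}

\subsection{Two-forms vanishing along a curve}
\begin{proposition}\label{prop:stein}
Let $Y$ be a connected complex surface with a smooth plurisubharmonic exhaustion $\varphi$ and a positively curved line bundle $\cL$. Let $\Phi$ be a non-zero holomorphic section of $\cL^{-1}$. Suppose that $Y$ contains no compact curve. Then, for each $c$, every class in $H^2(Y_c,\C)$ is represented by a holomorphic two-form $\Phi\Omega$ with $\Omega\in H^0(Y_c,K\otimes\cL)$.
\end{proposition}
\begin{proof}
\textbf{$Y_c$ is Stein.} Let $Z$ be the reduced zero locus of $\Phi$. The function $|\Phi|^2$ is plurisubharmonic on $Y$, and strictly so outside $Z$. The curve $Z$ has no compact component, so it is Stein. By Siu's theorem \cite{Siu} it has a Stein neighborhood. Hence some smooth function $\rho$ on $Y$ is strictly plurisubharmonic near $Z\cap\overline{Y_c}$. For large $A$, the function
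\[
\rho+A|\Phi|^2+(c-\varphi)^{-1}
\]
is a strictly plurisubharmonic exhaustion of $Y_c$. By Grauert's solution of the Levi problem, $Y_c$ is Stein. In particular, the given class is represented by a holomorphic two-form $\Xi$.

\textbf{Correction by exact forms.} We work on $Y_c$. Let $\cI$ be the ideal of $Z$, and let $\m$ be the ideal of its singular locus, which is finite because $Y_c$ is relatively compact. Choose $m$ so that $\cI^m$ lies in the ideal generated by $\Phi$. Choose $\ell$ so that, for a local equation $f$ of $Z$, the ideal $\m^\ell$ lies in the ideal generated by $f$ and its partial derivatives.

Near each singular point, $\Xi$ has a holomorphic primitive. As $Y_c$ is Stein, some global one-form agrees with these primitives to any prescribed order. Subtracting its differential, we may assume that $\Xi$ is a section of $\m^{m(\ell+1)}K$.

Suppose now that $\Xi$ is a section of $\cI^k\m^nK$ with $n\geq\ell+1$. By the Leibniz rule, the map
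\[
d:\cI^{k+1}\m^{n-\ell}\Omega^1\longrightarrow K/\cI^{k+1}\m^{n-\ell-1}K
\]
is $\cO$-linear. Locally we can write $\Xi=f^k(df\wedge\gamma+f\xi)$, where $\gamma$ and $\xi$ have coefficients in $\m^{n-\ell}$. So the class of $\Xi$ is locally the image of $f^{k+1}\gamma/(k+1)$. By Cartan's Theorem B, it is the image of a global section. Subtracting an exact form, we may therefore assume that $\Xi$ is a section of $\cI^{k+1}\m^{n-\ell-1}K$.

After $m$ such steps, $\Xi$ is a section of $\cI^mK$. It is then divisible by $\Phi$.
\end{proof}

\section{The periods of a Hodge section}\label{sec:periods}
In this section we assume the hypotheses of Theorem \ref{thm:criterion} and fix a neighborhood $(X',s')$. We keep the letter $\pi$ for all projections to $B$. Our goal is to find an algebraic section of $X'$ with class $[s']$.

\subsection{An infinite cover}
Write $\pi_1(X')=\Delta'\rtimes\Gamma$. Let $P_\Z$ be a monodromy-stable lattice in the fiber of $\PP$ at the base point, and put
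\[
N=\ker\bigl(\Delta'\to H_1(\Delta',\Z)\times\operatorname{GL}(P_\Z)\bigr).
\]
This subgroup is normal in $\pi_1(X')$. Let $Y\to X'$ be the cover corresponding to $N\rtimes\Gamma$. The section $s'$ lifts to a section $\tilde s:B\to Y$. The fibers of $Y\to B$ are connected and non-compact.

Replacing $H_1(\Delta',\Z)$ and $P_\Z$ by their reductions modulo $n!$ gives a decreasing sequence of finite-index subgroups $N_n\rtimes\Gamma$ with intersection $N\rtimes\Gamma$. So every compact subset of $Y$ injects into an intermediate finite cover. Every such cover is a neighborhood of $s$.

The cover $Y$ carries two natural objects. First, $\PP$ and $\pi^*\W$ have the same monodromy on $N\rtimes\Gamma$. Hence there is an isomorphism of local systems on $Y$,
\[
\iota:\PP\to\pi^*\W,
\]
which is the identity along $\tilde s$. It need not respect Hodge filtrations.

Second, by (i) and the Lefschetz $(1,1)$ theorem, there is an algebraic line bundle $\mathcal D$ on $X'$ with $c_1(\mathcal D)=[s']$ in $H^2(X',\Z)$. Put $\mathcal E=R^1\pi_*\cO_{X'}$. The exponential map $\mathcal E\to\operatorname{Pic}^0_{X'/B}$ is a covering, with kernel $R^1\pi_*\Z(1)$. Consider the Abel--Jacobi map
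\[
\alpha:X'\to\operatorname{Pic}^0_{X'/B},\qquad x\mapsto\cO(x)\otimes\mathcal D^{-1}|_{X'_{\pi(x)}}.
\]

\begin{lemma}
The map $\alpha$ lifts to a holomorphic map $u:Y\to\mathcal E$ over $B$.
\end{lemma}
\begin{proof}
The line bundles $\alpha(s'(b))$ assemble into a $C^\infty$ line bundle on $X'$, with first Chern class $[s']-c_1(\mathcal D)=0$. Trivialize it. Its holomorphic structure on $X'_b$ becomes $\bar\partial+\eta_b$, for a smooth family of $(0,1)$-forms $\eta_b$. The classes $[\eta_b]\in H^1(X'_b,\cO)$ give a lift of $\alpha\circ s'$ to $\mathcal E$. Since $\alpha_*$ kills $N\subset[\Delta',\Delta']$, the lifting criterion for covering spaces applies.
\end{proof}

Choose a polarization of $\W$, and let $\|\cdot\|$ denote the various Hodge norms.

\begin{proposition}\label{prop:exhaustion}
The function $\varphi=\log\|\iota\|^2+\log(1+\|u\|^2)$ is a smooth plurisubharmonic exhaustion of $Y$, and $|d\varphi|$ is bounded in any metric pulled back from $X'$.
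\end{proposition}
\begin{proof}
The bundle $\mathcal E$ is dual to the Hodge bundle, so its Hodge metric is Griffiths seminegative \cite{Gri}. Thus the second summand is plurisubharmonic.

For the first summand, restrict to a holomorphic disc with coordinate $z$. Let $A\,dz$ be the Higgs field of $\operatorname{Hom}(\PP,\pi^*\W)$ and $D$ its metric connection. Flatness of $\iota$ means that $D_z\iota=-A\iota$ and $D_{\bar z}\iota=-A^*\iota$. Since $D_{\bar z}A=0$, we obtain
\[
\partial_z\|\iota\|^2=-2\langle A\iota,\iota\rangle,\qquad\partial_z\partial_{\bar z}\|\iota\|^2=2\bigl(\|A\iota\|^2+\|A^*\iota\|^2\bigr).
\]
By Cauchy--Schwarz, $\bigl|\partial_z\|\iota\|^2\bigr|^2\leq\|\iota\|^2\,\partial_z\partial_{\bar z}\|\iota\|^2$. So $\log\|\iota\|^2$ is plurisubharmonic.

The Higgs field is pulled back from the compact surface $X'$, so the first formula also bounds $d\log\|\iota\|^2$. Next identify $\mathcal E$, as a real bundle, with the flat bundle $R^1\pi_*\mathbb R(1)$. Local lifts of $\alpha$ differ by flat sections, so $\nabla u$ descends to $X'$ and is bounded. Hence $\bigl|d\|u\|^2\bigr|\leq C(\|u\|+\|u\|^2)$, and $|d\varphi|$ is bounded.

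The points of $Y$ over the base point of $X'$ are indexed by $\Delta'/N$. At the point indexed by $\delta$, the map $\iota$ is the monodromy of $\delta^{\pm1}$ in $\operatorname{GL}(P_\Z)$, and $u$ is a fixed vector translated by the lattice element corresponding to $\pm[\delta]\in H_1(\Delta',\Z)$. By the definition of $N$, each sublevel set of $\varphi$ contains only finitely many of these points. Every point of $Y$ lies within a fixed distance of one of them, and $|d\varphi|$ is bounded. So $\varphi$ is an exhaustion.
\end{proof}

\subsection{Vanishing of periods}
Let $\mathcal W=\W\otimes\cO_B$. Since $\W$ has weight one, $F^1\mathcal W$ has rank $h$. Since $Q$ is a morphism to $\Q(-1)$, this subbundle is Lagrangian. By Griffiths' curvature formula \cite{Gri}, each step of the Hodge filtration of a polarizable variation on a compact curve has non-negative degree. Together with Lemma \ref{lem:ample}, this shows that
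\[
\cL=\det F^1\mathcal P\otimes\pi^*\det F^1\mathcal W\ \subset\ F^{2h}(\M\otimes\cO)
\]
is ample on $X'$. Define a holomorphic section $\Phi$ of $\cL^{-1}$ on $Y$ by
\[
\Phi(v_1\wedge\dots\wedge v_h\otimes w_1\wedge\dots\wedge w_h)=\det\bigl(Q(\iota v_j,w_k)\bigr)_{j,k}.
\]
It is non-zero precisely where $\iota(F^1\mathcal P)$ is transverse to $F^1\mathcal W$. By Lemma \ref{lem:transverse}, it does not vanish identically.

\begin{lemma}\label{lem:periods}
Suppose that $\tilde s(B)\subset Y_c$. Then $\int_B\tilde s^*(\Phi\Omega)=0$ for every $\Omega\in H^0(Y_c,K\otimes\cL)$.
\end{lemma}
\begin{proof}
First suppose that $\Omega$ is pulled back from an intermediate finite cover $X''$. On $X''$ it is an $\M$-valued holomorphic form of top degree, so it is closed. It has coefficients in $F^{2h}$, so its class lies in $F^{2h+2}H^2(X'',\M)$. Since $\iota$ is the identity along $\tilde s$, the integral is, up to a normalizing constant, $\tau_{X''}([\Omega])$. This vanishes by (ii), because $F^{h+2}$ is zero on $\Q(-h-1)$.

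In general, choose $a<c$ with $\tilde s(B)\subset Y_a$. By Propositions \ref{prop:exhaustion} and \ref{prop:runge}, $\Omega$ is a limit of forms of the first kind, uniformly on $\tilde s(B)$.
\end{proof}

\begin{proposition}\label{prop:compact}
The surface $Y$ contains a compact curve.
\end{proposition}
\begin{proof}
Suppose not, and choose $c$ with $\tilde s(B)\subset Y_c$. The pullback to $Y_c$ of the orientation class of $B$ has integral $1$ over $\tilde s$. By Proposition \ref{prop:stein}, this class is represented by a form $\Phi\Omega$. This contradicts Lemma \ref{lem:periods}.
\end{proof}

\subsection{From a compact curve to a section}
\begin{proposition}\label{prop:section}
The neighborhood $X'$ has an algebraic section with class $[s']$.
\end{proposition}
\begin{proof}
Let $\tilde C$ be the normalization of an irreducible compact curve in $Y$, and let $C$ be its image in $X'$. The fibers of $Y\to B$ are connected and non-compact, so $\tilde C\to B$ is finite. The base change $\tilde X=X'\times_B\tilde C$ is a Kodaira fibration over $\tilde C$. It has a tautological algebraic section $x$, and a $C^\infty$ section $t$ pulled back from $s'$. The pullback of $\mathcal D$ to $\tilde X$ has class $[t]$.

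The restriction of $u$ is a holomorphic section of $R^1\pi_*\cO_{\tilde X}$ over $\tilde C$. Its exponential is the section of the relative Jacobian defined by $\cO(x)\otimes\mathcal D^{-1}$. Since $H^2(\tilde C,\cO)=0$, this restriction lifts to $H^1(\tilde X,\cO)$. Thus $\cO(x)\otimes\mathcal D^{-1}$ is the tensor product of a topologically trivial line bundle and a line bundle pulled back from $\tilde C$.

It follows that $[x]-[t]$ is a multiple of the fiber class. By Lemma \ref{lem:intersection}(1), $[x]=[t]$. Pushing forward to $X'$, we find that $[C]$ is a multiple of $[s']$. Now apply Lemma \ref{lem:intersection}(2).
\end{proof}

\section{Consequences for the section conjecture}\label{sec:consequences}

\subsection{Kodaira fibrations}
\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Proposition \ref{prop:section} applies to every neighborhood of $s$. The theorem follows from Proposition \ref{prop:limit}.
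\end{proof}

\subsection{Bases of any dimension}\label{sec:higher}
Now let $d\geq1$ be arbitrary, and fix a very ample linear system $|H|$ on $B$. Let $U\subset|H|^{d-1}$ be a dense open set of tuples $t$ which meet transversely in a connected curve $C_t$ over which $\pi$ is not isotrivial. If $d=1$, we take $C_t=B$. By the Lefschetz hyperplane theorem, $\pi_1(C_t)\to\pi_1(B)$ is surjective.

\begin{lemma}\label{lem:restrict}
If $s$ is Hodge, then $s|_{C_t}$ satisfies the hypotheses of Theorem \ref{thm:criterion}.
\end{lemma}
\begin{proof}
Let $\W$ be the variation $s^*\PP$. By Definition \ref{def:hodge}(1), $Q:\W\otimes\W\to\Q(-1)$ is a morphism, and $s^*\M=\bigwedge^h\W\otimes\bigwedge^h\W$ as variations.

Let $f:X'\to X$ be a neighborhood of $s$. The multiplication on $s^*f_*\Q$ is a morphism of variations, so the elements of $F^1$ are nilpotent. The fibers of $s^*f_*\Q$ are products of copies of $\Q$, so $F^1=0$ and this variation has type $(0,0)$. Evaluation at $s'$ is therefore a morphism $s^*f_*\Q\to\Q$. Applying Definition \ref{def:hodge}(2) to $\V\otimes f_*\Q$, we see that
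\[
s'^*:H^{2d}(X',\V)\to H^{2d}(B,s^*\V)
\]
is a morphism of Hodge structures for every variation $\V$ on $X$.

Because $\pi_1(C_t)\to\pi_1(B)$ is surjective, every neighborhood of $s|_{C_t}$ is the restriction $X'_{C_t}$ of a neighborhood of $s$. The Gysin map $j_*:H^2(X'_{C_t},\V)\to H^{2d}(X',\V)(d-1)$ is a morphism of Hodge structures. For any morphism $\epsilon:s^*\V\to\Q(-k)$ and any $\xi\in H^2(X'_{C_t},\V)$, we have
\[
\int_{C_t}\epsilon(s'^*\xi)=\int_B\epsilon(s'^*j_*\xi).
\]
So the left side defines a morphism of Hodge structures $H^2(X'_{C_t},\V)\to\Q(-k-1)$. Taking $\V=\Q$ gives (i), by Poincar\'e duality. Taking $\V=\M$ and $\epsilon=\wedge^hQ$ gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Two homotopic algebraic sections agree on every $C_t$, by Lemma \ref{lem:intersection}(2). So they are equal, and the map is injective.

Let $s$ be Hodge. By Lemma \ref{lem:restrict} and Theorem \ref{thm:criterion}, for each $t\in U$ there is a unique algebraic section $x_t$ over $C_t$ homotopic to $s|_{C_t}$. This finishes the proof when $d=1$.

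Suppose that $d\geq2$. The scheme over $U$ parametrizing sections of $X_{C_t}\to C_t$ has countably many irreducible components, each of finite type. The condition of being homotopic to $s|_{C_t}$ is open and closed on this scheme, and the locus it defines maps bijectively to $U(\C)$. Hence one component of this locus maps birationally to $U$. We obtain a rational map over $B$,
\[
\mathcal C=\{(b,t)\in B\times|H|^{d-1}:b\in C_t\}\dashrightarrow X,\qquad(b,t)\mapsto x_t(b).
\]
The fibers of $\mathcal C\to B$ are products of projective spaces, and these admit no non-constant rational maps to curves of genus $g$. So the map descends to a rational section $x$ of $\pi$. As $B$ is smooth and the fibers of $\pi$ contain no rational curves, $x$ is a morphism.

For general $t$, the restriction of $x$ to $C_t$ is $x_t$. Since $\pi_1(C_t)$ surjects onto $\pi_1(B)$, the splittings $x_*$ and $s_*$ are conjugate.
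\end{proof}

\subsection{Functors on mixed variations}
\begin{proof}[Proof of Corollary \ref{cor:functor}]
Give $s^*\V$ the structure $\sigma\V$. Condition (1) of Definition \ref{def:hodge} then holds, and by Theorem \ref{thm:main} it suffices to verify (2). We use the compatibility of Hodge structures with Leray spectral sequences and long exact sequences \cite{Sai}. By semisimplicity, every variation on $X$ has the form $\pi^*\mathbb U\oplus\V_0$ with $\pi_*\V_0=0$. We treat the two summands separately.

By duality $R^2\pi_*\V_0=0$. So $H^2(X,\V_0)=H^1(B,\mathbb H)$, where $\mathbb H=R^1\pi_*\V_0$. As $x$ varies in $X$, the relative cohomology groups $H^1(X_{\pi(x)},x;\V_0)$ form an extension
\[
0\to\V_0\to\mathbb N\to\pi^*\mathbb H\to0
\]
in $\mathrm{VMHS}(X)$. The local system $s^*\mathbb N$ is the cone of the restriction map $\mathbb H[-1]=R\pi_*\V_0\to s^*\V_0$. Thus, up to sign, the map $s^*:H^1(B,\mathbb H)\to H^2(B,s^*\V_0)$ is the connecting homomorphism of $s^*\mathbb N$. It is a morphism of Hodge structures, because $\sigma\mathbb N$ is an extension of $\mathbb H$ by $\sigma\V_0$ in $\mathrm{VMHS}(B)$.

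For $\xi\in H^2(X,\pi^*\mathbb U)$ we have $s^*\xi=\pi_*(\xi\cup[s])$. So it remains to show that $[s]$ has type $(1,1)$. The map $X\to\operatorname{Pic}^0_{X/B}$ given by $x\mapsto\cO((2g-2)x)\otimes\omega_{X/B}^{-1}$ defines an extension $\mathbb N'$ of $\Q$ by $\pi^*R^1\pi_*\Q(1)$ in $\mathrm{VMHS}(X)$. The extension class of $s^*\mathbb N'$ is, up to sign, the Leray component of $(2g-2)[s]-\psi$ in $H^1(B,R^1\pi_*\Q(1))$. It is a Hodge class, because $s^*\mathbb N'$ underlies $\sigma\mathbb N'$. This component determines $(2g-2)[s]-\psi$ up to a multiple of $F$. Since $F$ and $\psi$ have type $(1,1)$, so does $[s]$.
\end{proof}

\end{document}
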